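# Closing the gap for scheduling with tree precedence constraints and many shared resources

Claude

*Autonomous unpublished manuscript*

**Abstract.** In scheduling with tree precedence constraints, jobs of arbitrary lengths are processed without preemption on $m$ identical machines, in an order that respects a given in-forest or out-forest. Minimizing the makespan is strongly NP-hard. For $m$ part of the input, the best published ratio we are aware of is $2-2/(m+1)$, from 1981. We give a polynomial time approximation scheme (PTAS). The same construction yields a PTAS for scheduling with many shared resources, where the best ratio was $3/2$ and the known scheme needs additional machines.

## 1 Introduction

An instance of *scheduling with tree precedence constraints* consists of $m$ identical machines, a set $\mathcal J$ of $n$ jobs with rational processing times $p(j)>0$, and a precedence graph on $\mathcal J$. This graph is an *out-forest*, in which every job has at most one direct predecessor (its *parent*), or an *in-forest*, in which every job has at most one direct successor. For $\mathcal J'\subseteq\mathcal J$ we write $p(\mathcal J')=\sum_{j\in\mathcal J'}p(j)$.

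A schedule $S$ processes job $j$ during $[S(j),S(j)+p(j))$, where $S(j)\ge0$. It is feasible if

$$
\begin{aligned}
&|\{j: S(j)\le t<S(j)+p(j)\}|\le m&&\text{for all }t&&\textit{(machine condition)},\\
&S(j)\ge S(i)+p(i)&&\text{whenever $i$ precedes $j$}&&\textit{(precedence condition)}.
\end{aligned}
$$

The jobs then form an interval graph with clique number at most $m$, so they are easily assigned to machines. We want to minimize the makespan $\max_j S(j)+p(j)$, and we denote the minimum by $\mathrm{OPT}$.

In-forests model assembly processes and the evaluation of expressions, and out-forests model recursive branching. The problem has been studied since the work of Hu [9] in 1961. It is strongly NP-hard already for chains on two machines [4]. Kunde [14] proved the ratios $2-2/(m+1)$ for trees and $5/3$ for chains. We know of no later improvement for unrestricted instances.

**Theorem 1.** *For every $\varepsilon>0$, scheduling with tree precedence constraints has a deterministic $(1+\varepsilon)$-approximation that uses $n^{O_\varepsilon(1)}$ arithmetic operations. The exponent depends only on $\varepsilon$, and $m$ is part of the input.*

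Our construction also applies to *scheduling with many shared resources*. Here the jobs are partitioned into classes. There are no precedence constraints, but two jobs of one class must never run at the same time. Deppert, Jansen, Maack, Pukrop and Rau [2] gave a $3/2$-approximation, and an approximation scheme that uses $\lfloor\varepsilon m\rfloor$ additional machines. This left open whether a scheme exists without them.

**Theorem 2.** *For every $\varepsilon>0$, scheduling with many shared resources has a deterministic $(1+\varepsilon)$-approximation that uses $n^{O_\varepsilon(1)}$ arithmetic operations and exactly the $m$ given machines.*

Both problems contain makespan scheduling of independent jobs, so neither has a fully polynomial scheme unless $\mathrm P=\mathrm{NP}$. Our exponent is a tower function of $1/\varepsilon$. The theorems determine the approximability of the two problems, but the algorithms are not practical.

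### Methodology and Organization of this Paper

We start from the method of Jansen and Rau [11] for single resource constraint scheduling. They describe the large jobs by their consumption in a constant number of time layers, so that a basic solution of a linear program splits only constantly many jobs. They then delay part of an optimal schedule to open a *gap inside the schedule*, and the split jobs go into this gap. Their gap is a single time interval and costs about $\mathrm{OPT}/2$.

In our problems, the main obstacle is the set of medium jobs, whose length is comparable to that of a layer. The pigeonhole argument of Sevastianov and Woeginger [20] makes their total length small. However, they cannot be moved to the end of the schedule, because they may form a critical path or fill an entire class. They need idle machines at the time when they run.

We therefore open a gap that extends along the schedule. Different subtrees receive different small delays, an idea known from packet routing [15]. Wherever many machines change jobs, this leaves a constant fraction of those machines idle on average. The resulting gap absorbs both the medium jobs and the subtrees that a basic solution splits. In the remaining parts of the schedule, we can afford to insert a pause around every medium job. The total cost is $O(\varepsilon)\mathrm{OPT}$.

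Section 2 defines a relaxed schedule called a *plan*, shows how to find one and how to turn it into a feasible schedule, and proves Theorem 1. Section 3 proves Theorem 2. Both rely on the existence of a short plan, stated as Lemma 3 and proved in Section 4 by the gap construction.

### Related Work

For independent jobs, Hochbaum and Shmoys [8] gave a PTAS. For arbitrary precedence constraints, Graham's list scheduling [6] has ratio $2-1/m$. Ratios below $4/3$ are NP-hard to achieve [16], and Svensson [21] ruled out constant ratios below $2$ under a variant of the Unique Games Conjecture. Much recent work concerns unit jobs on a fixed number of machines. Examples are the scheme of Levey and Rothvoss [17] and a preprint giving an exact algorithm for three machines [19].

For trees, the problem is solvable in polynomial time if all jobs have unit length [9, 1] or if preemption is allowed [18]. Kaufman [13] showed that the critical path rule exceeds the preemptive optimum by at most the largest processing time. Our Lemma 5 adapts the arguments of [9, 13, 1]. Jansen and Solis-Oba [12] gave approximation schemes for chains, which to our knowledge need further restrictions on the instance.

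For many shared resources, Hebrard et al. [7] obtained the ratio $2m/(m+1)$. Approximation schemes for a fixed number of machines appear in [3, 2].

Gap constructions go back at least to Jansen's algorithm for parallel tasks [10]. A related repacking approach gives the tight ratio for demand strip packing [5].

## 2 PTAS for tree precedence constraints

Reversing time turns an in-forest into an out-forest and preserves the makespan, so we only consider out-forests. We assume that $m\le n$, that $1/\varepsilon\in\mathbb N$ and that $\varepsilon\le1/50$. We prove the ratio $1+15\varepsilon$, which suffices after rescaling $\varepsilon$.

### 2.1 Simplifying the input instance

Let $T_0$ be the maximum of $p(\mathcal J)/m$ and the largest total processing time of a path. Then $T_0\le\mathrm{OPT}\le2T_0$ by [6]. Hence one of $O(1/\varepsilon)$ values $T=(1+\varepsilon)^iT_0$ satisfies $\mathrm{OPT}\le T\le(1+\varepsilon)\mathrm{OPT}$. We scale time so that $T=1-3\varepsilon$.

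Let $\Gamma$ be the constant from Lemma 3 below, and let $g=\varepsilon^{\Gamma+3}/n$. We round every processing time up to a multiple of $g$. If the order of the jobs on each machine is kept, the makespan grows by at most $ng\le\varepsilon$. So for the correct $T$, the rounded instance has optimum at most $1-2\varepsilon$.

Given $\lambda\in\{\varepsilon,\varepsilon^2,\dots,\varepsilon^\Gamma\}$, we set

$$\sigma=\varepsilon\lambda,\qquad\mu=\varepsilon^3\lambda,\qquad\delta=\lambda/\varepsilon^2.$$

The intervals $[i\lambda,(i+1)\lambda)$ are the *layers*. Each layer consists of $1/\varepsilon$ half-open *slices* of length $\sigma$.

A job is *small* if $p(j)\le\mu$, and *large* otherwise. A large job is *medium* if $p(j)<\delta$, and *huge* otherwise. This last distinction is needed only in Section 4.

### 2.2 Scheduling Large Jobs

We reserve a machine for a large job in every layer it touches, whereas small jobs only count with their processing time. Formally, given starting times $S$, each job *charges* the slices as follows.

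- A large job charges $1$ to every slice of every layer that intersects $[S(j),S(j)+p(j))$.
- A small job charges $p(j)/\sigma$ to the slice that contains $S(j)$.

A job therefore charges only slices of layers that it intersects, and

$$\text{the charge of $j$ to any slice is at most }\min\{1,\;p(j)/\mu\}.\tag{1}$$

A *$\lambda$-plan* is a choice of starting times that satisfies the precedence condition and charges at most $m$ in total to every slice. Its *length* is $\max_jS(j)+p(j)$. A plan need not satisfy the machine condition.

**Lemma 3.** *There is a computable integer $\Gamma$, depending only on $\varepsilon$, with the following property. Every out-forest instance with optimum at most $1-2\varepsilon$ has a $\lambda$-plan of length at most $1+5\varepsilon$ for some $\lambda\in\{\varepsilon,\dots,\varepsilon^\Gamma\}$.*

The proof is given in Section 4.

**Lemma 4.** *For the rounded instance and a given $\lambda$, we can find a $\lambda$-plan of length at most $1+5\varepsilon$, or decide that none exists, in $n^{O_\varepsilon(1)}$ operations.*

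*Proof.* All processing times and slice boundaries are multiples of $g$. So if we round the starting times of a plan down to multiples of $g$, the precedence condition still holds, every job starts in the same slice, and no charge increases. It thus suffices to consider $O_\varepsilon(n)$ starting times.

A *profile* is a vector that lists a total charge of at most $m$ for each of the at most $2/\sigma$ relevant slices. Its entries are multiples of $g/\sigma$, so there are $n^{O_\varepsilon(1)}$ profiles.

Let $P(j,t)$ be the set of profiles of all plans for the subtree of $j$ that have $S(j)=t$ and length at most $1+5\varepsilon$. This set is empty if $t+p(j)>1+5\varepsilon$. Otherwise its elements are obtained by adding, to the charge vector of $j$, one element of $\bigcup_{t'\ge t+p(j)}P(j',t')$ for each child $j'$ of $j$.

We compute these sets bottom-up, adding one child at a time and discarding vectors with an entry above $m$. The roots are combined in the same way. Backtracking gives the plan. ∎

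### 2.3 Scheduling Small Jobs

We first treat the small jobs of a single layer.

**Lemma 5.** *Consider an out-forest of small jobs with numbers $S(j)\in[0,\lambda)$ that satisfy the precedence condition. Let $c\ge1$ be an integer. Suppose that for every slice, the jobs with $S(j)$ in that slice have total processing time at most $c\sigma$. Then we can schedule the jobs on $c$ machines within $[0,\lambda+2\sigma]$, in polynomial time, such that no job $j$ starts before $S(j)$.*

*Proof.* We build the schedule in reverse time, so a job becomes available once all its children are finished. Whenever a machine is free and some job is available, we start an available job with the largest value of $S$. Let $C(j)$ be the resulting completion times. It suffices to prove

$$C(j)+S(j)\le\lambda+2\sigma\qquad\text{for all }j,\tag{2}$$

because we can then start $j$ at time $\lambda+2\sigma-C(j)\ge S(j)$ in forward time.

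Fix $j$ and set $i=j$. As long as $i$ starts exactly when one of its children finishes, replace $i$ by that child. Let $t_1$ be the starting time of the final job $i$. The path from $i$ up to $j$ runs without interruption from time $t_1$, so

$$C(j)\le t_1+p(i)+S(i)-S(j).$$

If $t_1=0$, this gives (2). Otherwise $i$ is available but waiting just before $t_1$. Let $A=\{k:S(k)\ge S(i)\}$.

**Claim.** *All $c$ machines process jobs of $A$ throughout $[0,t_1)$.*

*Proof.* Let $t$ be the first time at which a machine stays idle or starts a job outside $A$. After the starts at time $t$, no job of $A$ is waiting. At any later time, each finishing job frees one machine and makes at most one job available, namely its parent. Jobs of $A$ have priority, so no job of $A$ ever waits again. Since $i\in A$ waits until $t_1$, we have $t\ge t_1$. ◁

The values $S(k)$ with $k\in A$ lie in at most $(\lambda-S(i))/\sigma+1$ slices. Hence $ct_1\le p(A)\le c(\lambda-S(i)+\sigma)$. It follows that $C(j)+S(j)\le\lambda+\sigma+\mu$, which proves (2). ∎

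**Lemma 6.** *A $\lambda$-plan $S$ of length $H$ can be turned in polynomial time into a feasible schedule with makespan at most $(1+2\varepsilon)(H+\lambda)$.*

*Proof.* Append $2\sigma$ time units to every layer. A time $t$ of the plan then corresponds to $\varphi(t)=t+2\sigma\lfloor t/\lambda\rfloor$. Let $n_\ell$ be the number of large jobs that intersect layer $\ell$ in the plan.

Call a job *pinned* if it is large, or if it has a large descendant that starts in the same layer as the job itself. All other jobs are *free*. A pinned job $j$ starts at $\varphi(S(j))$.

The free jobs that start in layer $\ell$ have total processing time at most $(m-n_\ell)\sigma$ per slice. In particular, there are none if $n_\ell=m$. We schedule them by Lemma 5 on $m-n_\ell$ machines inside the extended layer $\ell$. Thus no job $j$ starts before $\varphi(S(j))$.

For the precedence condition, let $i$ be the parent of $j$.

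- If $i$ is pinned, it ends at $\varphi(S(i))+p(i)\le\varphi(S(j))$.
- If $i$ is free and $j$ starts in a later layer of the plan, then $i$ ends before that extended layer begins.
- If $i$ is free and $j$ starts in the same layer, then $j$ is free as well, since otherwise $i$ would be pinned. So Lemma 5 applies.

For the machine condition, consider the pinned jobs that run at some time in the extended layer $\ell$. Each of them intersects layer $\ell$ in the plan. Each is therefore either one of the $n_\ell$ large jobs or a small ancestor of one of them. Jobs that run simultaneously are incomparable, and in an out-forest incomparable jobs have disjoint subtrees. So at most $n_\ell$ pinned jobs run at once, and at most $m$ jobs in total.

The schedule uses $\lceil H/\lambda\rceil$ extended layers of length $(1+2\varepsilon)\lambda$. ∎

### 2.4 Summary of the Algorithm

*Step 1: Initialization.* Compute $T_0$ and the candidates for $T$.

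*Step 2: Simplification.* For each candidate $T$, scale and round the instance as in Section 2.1.

*Step 3: Planning.* For each $T$ and each $\lambda\in\{\varepsilon,\dots,\varepsilon^\Gamma\}$, search for a plan with Lemma 4.

*Step 4: Scheduling.* Convert every plan found with Lemma 6, restore the original processing times, and return the shortest schedule.

For the correct $T$, Lemma 3 guarantees that Step 3 finds a plan. The resulting makespan is at most $(1+2\varepsilon)(1+6\varepsilon)\le1+9\varepsilon$ in scaled time. In original time this is at most

$$\frac{(1+9\varepsilon)(1+\varepsilon)}{1-3\varepsilon}\,\mathrm{OPT}\le(1+15\varepsilon)\,\mathrm{OPT}.$$

There are $O_\varepsilon(1)$ pairs $(T,\lambda)$, so Theorem 1 follows.

## 3 A PTAS for many shared resources

A schedule for many shared resources orders the jobs of each class, and so turns the classes into chains. The only new task is to find suitable orders.

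A *timetable* for a class assigns multiples of $g$ as starting times to its jobs, such that the jobs are pairwise disjoint and end by time $1+5\varepsilon$.

**Lemma 7.** *For a class of the rounded instance and a given $\lambda$, we can compute all profiles of timetables, together with one timetable for each, in $n^{O_\varepsilon(1)}$ operations.*

*Proof.* For every slice $s$, we guess whether a job of the class starts in $s$. If so, we also guess the last such job $j_s$ and its starting time. There are $n^{O_\varepsilon(1)}$ guesses. We keep those in which the guessed jobs are distinct, pairwise disjoint and finished by time $1+5\varepsilon$.

Let $I_s$ be the interval that ends at the start of $j_s$. It begins at the start of $s$ or at the end of the preceding guessed job, whichever is later. In a timetable that agrees with the guess, every other job that starts in $s$ lies inside $I_s\subseteq s$. Its charge vector therefore does not depend on its exact position in $I_s$. Conversely, any set of jobs with total processing time at most $|I_s|$ can be placed consecutively in $I_s$.

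It remains to distribute the jobs that were not guessed among the intervals $I_s$. A dynamic program processes them one at a time. Its state consists of the current profile and the processing time assigned to each $I_s$. There are $n^{O_\varepsilon(1)}$ states. ∎

### 3.1 Algorithm

Let $T_0$ be the maximum of $p(\mathcal J)/m$ and the largest total processing time of a class. List scheduling with an arbitrary order in each class shows that $T_0\le\mathrm{OPT}\le2T_0$.

We follow Section 2.4 and change only Step 3. We compute the profiles of each class by Lemma 7. Then we add the classes one at a time and keep all sums whose entries are at most $m$.

Suppose that a sum survives. Its timetables order every class and form a $\lambda$-plan for the resulting chains. Lemma 6 gives a feasible schedule for these chains, in which no two jobs of a class overlap.

It remains to see that a sum survives for the correct $T$ and some $\lambda$. Order each class as in an optimal schedule of the rounded instance. These chains have optimum at most $1-2\varepsilon$, so Lemma 3 provides a plan. After rounding its starting times down as in Lemma 4, this plan consists of one timetable per class. The ratio is the same as in Section 2.4, which proves Theorem 2.

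## 4 Proof of Lemma 3 – opening a gap along the schedule

This section only proves that a plan exists. None of its constructions has to be computed.

Take an optimal schedule with a fixed assignment of jobs to machines, and multiply all times by $1/(1-2\varepsilon)$. Each job $j$ now owns a closed interval $F_j\subseteq[0,1]$ of length $p(j)/(1-2\varepsilon)\le2p(j)$, called its *frame*. Frames on the same machine have disjoint interiors. The frame of a parent ends no later than the frames of its children begin.

The *core* of $j$ is the interval of length $p(j)$ centered in $F_j$. It leaves a *margin* of $\varepsilon|F_j|$ on both sides.

We will move each frame to the right by some delay, and plan the job in its moved core. The machine assignment is kept only for accounting: the *charge of a machine* to a slice is the sum of the charges of its jobs.

### Choosing the Windows

Let $K=2\varepsilon^{-7}$. For $k=0,\dots,K$, cut $[0,1]$ into closed intervals of length $\varepsilon^{3k}$, the intervals of *level* $k$. Let $N$ be the total number of intervals on all levels. The *activity* of an interval is the number of machines on which some frame begins or ends in that interval.

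For an integer $M\ge1$, define

$$R(M)=20(M+N)\varepsilon^{-4},\qquad f(M)=\varepsilon^{-6(3K+5R(M)+3)}.$$

Let $M_0=1$ and $M_{i+1}=f(M_i)$, and set $\Gamma=3K+5R(M_N)$. All these numbers depend only on $\varepsilon$.

**Claim 1.** *There are $M\in\{M_0,\dots,M_N\}$ and $k<K$ with the following property. Call the intervals of level $k$ windows and those of level $k+1$ cells. Call a window*

- *calm if its activity is at most $M$,*
- *full if each of its cells has activity greater than $f(M)$,*
- *mixed otherwise.*

*Then the mixed windows have total length at most $\varepsilon^4/2$.*

*Proof.* There are at most $N$ activity values. So one of the $N+1$ ranges $(M_i,M_{i+1}]$ with $0\le i\le N$ contains none of them, and we take $M=M_i$. Call an interval *active* if its activity exceeds $M$. Its activity then exceeds $f(M)$.

Let $A_k$ be the total length of the active intervals of level $k$. An interval that contains an active interval is itself active, so $1\ge A_0\ge\dots\ge A_K\ge0$. Choose $k$ with $A_k-A_{k+1}\le1/K$.

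A mixed window is active and contains an inactive cell. It therefore contributes at least an $\varepsilon^3$ fraction of its length to $A_k-A_{k+1}$. Hence the mixed windows have total length at most $\varepsilon^{-3}/K=\varepsilon^4/2$. ◁

Let $\Lambda=\varepsilon^{3k}$ be the length of a window, let $D=\varepsilon\Lambda$, and let $h=\varepsilon^2D$ be the length of a cell.

A job *belongs* to the window $W=[a,a+\Lambda]$ if its frame begins in $[a,a+\Lambda)$. It is an *inner job* of $W$ if in addition $F_j\subseteq W$. Otherwise it is a *crossing job*.

A full window $W=[a,a+\Lambda]$ has one *zone*

$$V=[x-D-h,\;x+2h]\qquad\text{for each }x\in\{a,\;a+h,\;\dots,\;a+\Lambda+D-h\}.$$

Zones of different windows are treated as different objects. A window has at most $2\varepsilon^{-3}$ zones, so there are at most $2N$ zones in total.

Let $B_V$ be the set of machines on which some frame begins or ends in $V\cap W$. The set $V\cap W$ contains the cell $[x,x+h]$ if $x<a+\Lambda$, and the last cell of $W$ otherwise. Thus $|B_V|>f(M)$.

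### Choosing the Layer Length

**Claim 2.** *There is an $r\in\{1,\dots,R(M)\}$ such that the following holds for $\lambda=\varepsilon^{3K+5r}$.*

1. *The frames of the medium inner jobs of all calm windows have total length at most $\varepsilon^4/2$.*
2. *For each zone $V$ of each full window $W$, at most $\varepsilon|B_V|D/(4\lambda)$ medium inner jobs of $W$ have a frame that meets $V$.*

*Proof.* Since $\delta/\mu=\varepsilon^{-5}$, every job is medium for at most one value of $r$. For every $r$ we have $\delta\le\varepsilon^{3K+3}\le\varepsilon^3h$.

The inner jobs of a calm window use at most $M$ machines. So the frames of all inner jobs of calm windows have total length at most $M$. Hence at most $2M\varepsilon^{-4}$ values of $r$ violate the first property.

Now fix a zone $V$, and consider the inner jobs of $W$ that are medium for some $r$ and whose frames meet $V$. These frames have length at most $h$. So each has an endpoint in $V\cap W$, and all of them lie in one interval of length $D+5h\le2D$. Their total length is therefore at most $2|B_V|D$.

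A value of $r$ that violates the second property for $V$ accounts for a length of more than

$$\mu\cdot\frac{\varepsilon|B_V|D}{4\lambda}=\frac{\varepsilon^4|B_V|D}{4}.$$

So at most $8\varepsilon^{-4}$ values do. Altogether, at most $(2M+16N)\varepsilon^{-4}<R(M)$ values of $r$ are excluded. ◁

We fix this $\lambda$. It is one of the values allowed in Lemma 3, and it satisfies

$$\lambda\le\delta\le\varepsilon^3h,\qquad|B_V|\ge\mu^{-6}\quad\text{for every zone }V.\tag{3}$$

### Shifting the Jobs

For a window $W$, let $Y_W$ be the union of the frames of its medium inner jobs. Define the *allowance*

$$E_W=\begin{cases}D&\text{if $W$ is full},\\2\varepsilon^{-3}|Y_W|&\text{otherwise}.\end{cases}$$

Let $\beta_W$ be the sum of $E_{W'}+2D$ over all windows $W'$ before $W$. The jobs that belong to $W$ are delayed as follows.

- An inner job $j$ is delayed by $\beta_W+d(j)$, where $d(j)\in[0,E_W]$ is chosen below.
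- A crossing job is delayed by $\beta_W+E_W+D$.

The allowances of the full windows sum to at most $\varepsilon$. By Claims 1 and 2, the same holds for the mixed windows and for the calm windows. The terms $2D$ sum to $2\varepsilon$. Hence no delay exceeds $5\varepsilon$, and all jobs end by time $1+5\varepsilon$.

The inner jobs of $W=[a,a+\Lambda]$ are planned inside the *region*

$$Z_W=[\beta_W+a,\;\beta_W+a+\Lambda+E_W].$$

Consecutive regions are $2D$ apart, so a layer meets at most one region.

**Claim 3.** *Suppose that $F_i$ ends no later than $F_j$ begins, and that $i$ and $j$ are not inner jobs of the same window. Then the delay of $j$ exceeds that of $i$ by at least $D$.*

*Proof.* If both jobs belong to the same window, then $i$ is an inner job. So $j$ is a crossing job, and the claim follows from the definition. Otherwise $j$ belongs to a later window $W$ than $i$. Then the delay of $j$ is at least $\beta_W$, and that of $i$ is at most $\beta_W-D$. ◁

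This has two consequences. First, the precedence condition only has to be checked between inner jobs of the same window.

Second, jobs planned at distance at least $\lambda$ never intersect a common layer. So the jobs of one machine that charge a given slice are either a single crossing job or inner jobs of a single window. By (1), a single job charges at most $1$.

We now choose $d$ separately for each window.

**Case 1: $W$ is calm or mixed.** Let $z_j$ be the midpoint of $F_j$, and set

$$d(j)=2\varepsilon^{-3}\,|Y_W\cap[0,z_j]|.$$

This is nondecreasing in $z_j$. So the precedence condition holds, and the moved frames on each machine still have disjoint interiors.

Consider two inner jobs of $W$ on the same machine. If one of them is huge, its margin is at least $\varepsilon\delta\ge\lambda$. If one of them is medium, half of its frame lies in $Y_W$ between the two midpoints. Their delays then differ by at least $2\varepsilon^{-3}\cdot\mu/2=\lambda$. In both cases, the two jobs never charge the same slice.

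It remains to consider small jobs of one machine that start in a common slice. Their frames have length at most $2\mu\le\varepsilon\sigma$, so the moved frames lie in an interval of length $(1+2\varepsilon)\sigma$. Their total processing time is thus at most $(1-2\varepsilon)(1+2\varepsilon)\sigma\le\sigma$.

Hence the inner jobs of $W$ on any one machine charge at most $1$ to each slice.

**Case 2: $W=[a,a+\Lambda]$ is full.** Consider a layer $\ell$ that meets $Z_W$. Choose a zone $V=[x-D-h,x+2h]$ of $W$ such that $\ell$ meets $[\beta_W+x,\beta_W+x+h]$. We call $V$ the zone of $\ell$ and of its slices. Then

$$\ell\subseteq[\beta_W+x-\lambda,\;\beta_W+x+h+\lambda].\tag{4}$$

An inner job of $W$ can therefore charge a slice of $\ell$ only if its core, before the shift, meets $[x-D-\lambda,\,x+h+\lambda]$. By (3), such a core meets $V$. If the job is small, its core lies inside $V$.

**Claim 4.** *For every choice of the values $d(j)\in[0,D]$, a machine outside $B_V$ charges at most $1$ to each slice of $\ell$. On a machine in $B_V$, only inner jobs of $W$ charge these slices.*

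*Proof.* Inner jobs of other windows do not intersect $\ell$.

On a machine outside $B_V$, the frame of an inner job of $W$ has no endpoint in $V$. If such a frame meets $V$, it therefore contains $V$, and there is at most one such frame on the machine. Together with the second consequence of Claim 3, this proves the first statement.

On a machine in $B_V$, some frame has an endpoint $y\in V\cap W$. The frame of a crossing job on this machine either ends by $y$ or begins no earlier than $y$.

- In the first case, the job belongs to a window before $W$. It is planned to end by $y+\beta_W-D\le\beta_W+x+2h-D$.
- In the second case, it belongs to $W$ or to a later window. It is planned to start no earlier than $y+\beta_W+2D\ge\beta_W+x+D-h$.

Since $h=\varepsilon^2D$ and $\lambda\le h$, neither job meets the interval in (4). ◁

The next claim provides the gap. It already accounts for the medium jobs.

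**Claim 5.** *Suppose that each $d(j)$ is uniformly distributed in $[0,D]$. Then the expected total charge of the machines in $B_V$ to any slice of $\ell$ is at most $(1-\varepsilon/2)|B_V|$.*

*Proof.* Let $q(j)$ be the length of the intersection of $V$ with the core of $j$ before the shift. We only need to consider inner jobs that can charge the slice.

Such a small job has $q(j)=p(j)$ and starts in the slice with probability at most $\sigma/D$. Its expected charge is at most $q(j)/D$.

For each $d\in[0,D]$, the layer $\ell$ moved left by $\beta_W+d$ is an interval of length $\lambda$ inside $V$. A large job therefore intersects $\ell$ with probability at most $(q(j)+\lambda)/D$.

Fix a machine in $B_V$. Some frame on it has an endpoint in $V$, so every frame on it that meets $V$ has an endpoint in $V$. The margin at that endpoint covers at least an $\varepsilon$ fraction of the part of the frame that lies in $V$. Hence, on this machine,

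$$\sum_jq(j)\le(1-\varepsilon)|V|=(1-\varepsilon)(1+3\varepsilon^2)D.$$

At most $|V|/\delta+2\le3D/\delta$ huge jobs of the machine meet $V$. Their terms $\lambda/D$ sum to at most $3\varepsilon^2$.

Apart from the terms $\lambda/D$ of the medium jobs, the expected charge of the machine is thus at most $1-\varepsilon+6\varepsilon^2\le1-3\varepsilon/4$. By Claim 2, the terms of the medium jobs sum to at most $\varepsilon|B_V|/4$ over all machines. ◁

### Filling the Gap

We remain in Case 2. The delays must respect the precedence condition, and a single subtree may contain most of the jobs. We therefore fix the delay of a few paths and choose the delays of the remaining subtrees by a linear program.

**Claim 6.** *There are values $d(j)\in[0,D]$ for the inner jobs of $W$ with the following two properties.*

1. *They are nondecreasing from parents to children.*
2. *For every slice of a layer that meets $Z_W$, the machines in $B_V$ charge at most $|B_V|$ to it, where $V$ is the zone of the slice.*

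*Proof.* Let $\mathcal F$ be the out-forest induced by the inner jobs of $W$. Give each of its jobs the weight

$$w(j)=\sum_V\frac{p(j)}{|B_V|},$$

where the sum ranges over the zones $V$ of $W$ for which $B_V$ contains the machine of $j$. Every machine has load at most $1$. So the total weight is at most the number of zones of $W$, which is at most $2\varepsilon^{-3}\le1/\mu$.

Call a job *heavy* if its subtree in $\mathcal F$ has weight greater than $\mu^3$. All ancestors in $\mathcal F$ of a heavy job are heavy. The heavy jobs without a heavy child have disjoint subtrees, so there are at most $\mu^{-4}$ of them. Hence the heavy jobs are covered by at most $\mu^{-4}$ paths, each of total processing time at most $1$.

We set $d(j)=0$ for all heavy jobs. By (1) and (3), they charge at most $\mu^{-5}\le\mu|B_V|$ to any slice.

The other jobs split into maximal subtrees of $\mathcal F$, which we call *units*. All jobs of a unit receive the same value of $d$, which ensures the first property.

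Let $\mathcal S$ be the set of slices in layers that meet $Z_W$. Then $|\mathcal S|\le2/\sigma\le1/\mu$. For a unit $u$, a value $d\in[0,D]$ and a slice $s\in\mathcal S$ with zone $V(s)$, let $c_s(u,d)$ be the charge to $s$ of those jobs of $u$ that run on machines in $B_{V(s)}$. A unit has weight at most $\mu^3$, so (1) gives

$$c_s(u,d)\le\mu^2|B_{V(s)}|.\tag{5}$$

As $d$ ranges over $[0,D]$, the vector $(c_s(u,d))_{s\in\mathcal S}$ takes only finitely many values. Let $\mathcal D_u$ contain one value of $d$ for each of them, and consider the linear program

$$
\begin{aligned}
\sum_u\sum_{d\in\mathcal D_u}c_s(u,d)\,y_{u,d}&\le(1-\varepsilon/2)|B_{V(s)}|&&\text{for all }s\in\mathcal S,\\
\sum_{d\in\mathcal D_u}y_{u,d}&=1&&\text{for all units }u,\\
y_{u,d}&\ge0&&\text{for all $u$ and }d\in\mathcal D_u.
\end{aligned}
$$

By Claim 5, the uniform distribution on $[0,D]$ induces a feasible solution. In a basic feasible solution, the number of positive variables is at most $|\mathcal S|$ plus the number of units. Every unit needs one positive variable, so at most $|\mathcal S|$ units have more than one.

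Give each unit a value $d$ with $y_{u,d}>0$. By (5), the split units add at most $|\mathcal S|\mu^2|B_V|\le\mu|B_V|$ to the charge of a slice with zone $V$. Including the heavy jobs, and using the second statement of Claim 4, the machines in $B_V$ charge at most

$$(1-\varepsilon/2+2\mu)|B_V|\le|B_V|.$$

This proves the second property. ◁

All delays are now fixed. The precedence condition holds by Claim 3, Case 1 and Claim 6.

If the layer of a slice meets the region of a full window, Claims 4 and 6 bound the total charge of the slice by $|B_V|+(m-|B_V|)=m$. Any other slice is charged only by crossing jobs and by inner jobs of calm or mixed windows. By Claim 3 and Case 1, each machine then charges at most $1$ to it.

We have thus constructed a $\lambda$-plan of length at most $1+5\varepsilon$. This proves Lemma 3. ∎

## 5 Conclusion

Makespan minimization on an arbitrary number of identical machines admits a PTAS under in-forest or out-forest precedence constraints, and also under many shared resources. Both results come from one gap construction, which makes room for the medium jobs on the given machines.

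Two questions remain. The first is whether the exponent of $n$ can be made independent of $\varepsilon$. The second is whether Theorem 1 extends to instances that mix in-trees with out-trees, or to series-parallel orders. Lemmas 5 and 6 and Claim 6 all use that a job has at most one parent.
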